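\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{coroalph}{Corollary}
\renewcommand{\thecoroalph}{\Alph{coroalph}}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Lo}{\otimes^{\mathbb{L}}}

\begin{document}
\title{Homological stability for configuration spaces of anyons}
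\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be any object of a complex braided fusion category. We determine how the homology of the $n$th braid group with coefficients in $V^{\otimes n}$ behaves for large $n$. It stabilises, up to periodicity, if and only if $\dim\Hom(V,B)\leq 1$ for every condensable algebra $B$. In that case we identify the stable homology, in a linear range whose slope depends only on the dimension of the category. Otherwise every Betti number grows quasi-polynomially, with a degree that we compute.

Oriented configuration spaces of the plane and Hurwitz spaces are special cases. As applications we compute the stable homology of Hurwitz spaces with twisted coefficients, and of the $SU(2)$ quantum representations of braid groups. For a non-invertible simple label the latter vanishes except in three cases, of types $E_6$ and $E_8$.
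\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix an algebraically closed field $k$ and a braided fusion category $\cC$ over $k$ of non-zero global dimension. (The last condition is automatic in characteristic zero.) For $V\in\cC$, the braid group $\beta_n=\pi_1C_n(\mathbb{R}^2)$ acts on $V^{\otimes n}$, and we put
\[
H_i(V)=\bigoplus_{n\geq 0}H_i(\beta_n;V^{\otimes n}).
\]
We call $i$ the \emph{degree} and $n$ the \emph{weight}. Each summand is an object of $\cC$. Applying $\Hom(X,-)$ to it gives the homology of the unordered configuration space $C_n(\mathbb{R}^2)$ with coefficients in $\Hom(X,V^{\otimes n})$, the state space of $n$ `anyons' of type $V$ and total charge $X$.

Such a state is a global parameter in the sense of Palmer \cite{Pal}: it belongs to the configuration as a whole. The odd line in super vector spaces gives the sign representation, and hence oriented configuration spaces. Yetter--Drinfeld modules over a finite group give Hurwitz spaces and local systems on them. Quantum groups at roots of unity give the Jones representations and their generalisations.

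There is usually no map which adds a single anyon. The available stabilisation maps are the multiplications by elements of the commutative graded ring
\[
Z=Z(V)=\Hom(\one,H_0(V)).
\]
We describe them using \emph{condensable algebras}, that is, commutative separable algebras $B$ in $\cC$ with $\Hom(\one,B)=k$. The local $B$-modules form a braided fusion category $\cC_B^0$ with unit $B$, and the largest local quotient of $V\otimes B$ is an object $V_B$ of it (see \S\ref{subsec:cond}). Tensor powers of $V_B$ are always taken in $\cC_B^0$. Let $D$ be the Frobenius--Perron dimension of $\cC$, and let
\[
m(V)=\max\{\dim\Hom(V,B) : B\text{ condensable}\}.
\]

\begin{mainthm}
Let $V$ be any object of $\cC$.
\begin{enumerate}
\item[(a)] The ring $Z$ is generated by finitely many homogeneous elements $x_1,\dots,x_r$ of weight at most $D$, and each $H_i(V)$ is a finitely generated $Z$-module. The iterated mapping cone of the stabilisation maps $x_1,\dots,x_r$ has no homology in degree $i$ and weight $n\geq D(2i+1)$.
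\item[(b)] The maximal ideals $y\subset Z$ correspond bijectively to isomorphism classes of pairs $(B,\varphi)$, where $B$ is condensable and $\varphi\colon V\to B$ generates $B$ as an algebra. If $y'\subset Z(V_B)$ is the maximal ideal determined by $\varphi$, then the natural map of completions
\[
H_i(V)^\wedge_y\longrightarrow H_i(V_B)^\wedge_{y'}
\]
is an isomorphism for all $i$.
\item[(c)] Suppose that $m(V)\leq 1$. Then the natural map
\[
H_i(\beta_n;V^{\otimes n})\longrightarrow\bigoplus_B H_i(\beta_n;V_B^{\otimes n})^{\Aut(B)}
\]
is an isomorphism for $n\geq 2D(i+r+2)$. The sum is over the finitely many isomorphism classes of condensable algebras generated by a non-zero morphism from $V$, so it is zero if $m(V)=0$. In this range the summand indexed by $B$ depends only on $n$ modulo $|\Aut(B)|$.
\item[(d)] Suppose that $m(V)\geq 2$. Then for every $i\geq 0$ the length of $H_i(\beta_n;V^{\otimes n})$ agrees, for large $n$, with a quasi-polynomial of degree exactly $m(V)-1$.
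\end{enumerate}
\end{mainthm}

\begin{rmk}\label{rmk:explicit}
In (c), the group $\Aut(B)$ acts on the line $\Hom(V,B)$ by a faithful character $\chi$. Write $B_{[n]}\subseteq B$ for the part on which it acts by $\chi^n$. The object $V_B$ contains the unit of $\cC_B^0$ exactly once, so after condensing there is an ordinary map which adds one point. If $V_B\cong B$, then the summand indexed by $B$ is $H_i(\beta_n;k)\otimes B_{[n]}$.
\end{rmk}

\subsection{Background}

\subsubsection*{Constant and abelian coefficients}
Stability for braid groups is due to Arnol'd \cite{Arn}, and for configuration spaces of open manifolds to McDuff \cite{McD} and Segal \cite{Seg}. Palmer \cite{Pal} proved it for oriented configuration spaces, with slope $\frac13$. Randal-Williams and Wahl \cite{RWW} obtained the same slope for abelian coefficients in a general setting.

\subsubsection*{Hurwitz spaces}
Ellenberg, Venkatesh and Westerland \cite{EVW} proved stability for Hurwitz spaces under a `non-splitting' hypothesis; see also \cite{RW}. Bianchi and Miller \cite{BM} proved finite generation without it. Landesman and Levy \cite{LL1,LL2,LL3} proved integral stability for the connected Hurwitz spaces of all finite racks, and computed the stable homology away from finitely many primes. These are the results closest to ours. They concern representations in which $\beta_n$ permutes a basis of $V^{\otimes n}$.

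\subsubsection*{Braided vector spaces}
Ellenberg, Tran and Westerland \cite{ETW} studied $H_i(\beta_n;V^{\otimes n})$ for general braided vector spaces. The stability and vanishing theorems known in that generality are conditional. Ellenberg and Landesman \cite{EL} assume stability in degree zero, Ellenberg and Shusterman \cite{ES} assume vanishing in degree zero, and Ma \cite{Ma1,Ma2} extrapolates nearly optimal ranges from the homology in low weights. The Main Theorem makes no assumption on $V$. In characteristic zero it applies to every finite rack with a cocycle of finite order, since these come from Yetter--Drinfeld modules over finite groups \cite{AG}. It also applies when $V$ has no underlying vector space and the monodromy is infinite. We know of no earlier description of the stable homology for such quantum representations.

\subsection{Remarks}

\begin{rmk}
We borrow several ideas. The arc complex is used as in \cite{EVW,RW}, and the induction in Lemma \ref{lem:Abar} follows \cite{ES}. Taking the cone of several central operators at once, and detecting stable homology with two-sided bar constructions, are ideas of Landesman and Levy \cite{LL1,LL2}. Lemma \ref{lem:key} is modelled on the computation of rack cohomology by Etingof and Gra\~na \cite{EG}. Part (b) is an analogue of Luna's slice theorem. Finite generation of invariants in symmetric fusion categories is due to Venkatesh \cite{Ven}.
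\end{rmk}

\begin{rmk}
We treat only configurations in the plane, and only field coefficients. We do not claim that the slope $\frac1{2D}$ is optimal. In case (d), the linear range is proved for the mapping cone in (a), but not for the onset of quasi-polynomiality.
\end{rmk}

\subsection{Corollaries}

Let $SU(2)_\ell$ be the complex fusion category of $\mathfrak{sl}_2$ at level $\ell$, with its standard braiding and simple objects $V_0=\one,V_1,\dots,V_\ell$.

\begin{coroalph}\label{coro:A}
Let $0<j<\ell$. In the range given in \textup{(c)}, we have $H_i(\beta_n;V_j^{\otimes n})=0$, except that for $i\in\{0,1\}$
\[
H_i(\beta_n;V_j^{\otimes n})\cong
\begin{cases}
V_0\oplus V_6 & \text{if }(\ell,j)=(10,6),\\
V_0\oplus V_{10}\oplus V_{18}\oplus V_{28} & \text{if }(\ell,j)=(28,10)\text{ or }(28,18).
\end{cases}
\]
\end{coroalph}

Next let $G$ be a finite group whose order is invertible in $k$, and let $V=\bigoplus_g V(g)$ be a simple Yetter--Drinfeld module whose support $c$ generates $G$. Let $V^{\otimes n}_{\mathrm{gen}}$ be the sum of the spaces $V(g_1)\otimes\dots\otimes V(g_n)$ over tuples which generate $G$. Then $H_*(\beta_n;V^{\otimes n}_{\mathrm{gen}})$ is the homology of a local system on the Hurwitz space of connected $G$-covers with branching in the conjugacy class $c$.

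\begin{coroalph}\label{coro:B}
For $n\geq 2|G|^2(i+r+2+\log_2|G|)$,
\[
H_i(\beta_n;V^{\otimes n}_{\mathrm{gen}})\cong H_i(\beta_n;k)\otimes\bigoplus_B B_{[n]}.
\]
Here $B$ runs over the isomorphism classes of twisted group algebras $k^\alpha[G]$, with $G$ acting by conjugation, which contain $V$. In particular the homology vanishes in this range if $\dim V(g)>1$ for $g\in c$.
\end{coroalph}

For the trivial local system $V=k[c]$ this stable homology was found in \cite{LL2}, and we obtain a different proof.

\subsection*{Layout of the paper}
Section \ref{sec:setup} fixes definitions and section \ref{sec:sketch} gives an overview. Section \ref{sec:zero} treats degree zero. Section \ref{sec:ss} constructs a spectral sequence, which gives the range in section \ref{sec:conn} and the comparison of completions in section \ref{sec:cond}. The Main Theorem is proved in section \ref{sec:proof} and its corollaries in section \ref{sec:coro}. Two lemmas about fusion categories are proved in the appendix.

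\section{Definitions and set-up}\label{sec:setup}

\subsection{Fusion categories}
Our reference is \cite{EGNO}. We take $\cC$ to be strict and write $c_{X,Y}$ for its braiding. We write $d$ for Frobenius--Perron dimension, so that $D=\sum_X d(X)^2$, and put $N=\lfloor D\rfloor$. Sums over $X$ run over the simple objects. In the real Grothendieck ring,
\begin{equation}\label{eq:regular}
\sum_X d(X)[X\otimes Y]=d(Y)\sum_X d(X)[X]=\sum_X d(X)[Y\otimes X].
\end{equation}

An \emph{ind-object} $Y$ is an arbitrary direct sum of simple objects, and $Y^\inv=\Hom(\one,Y)$. If a commutative ring acts on $Y$, then finite generation, support and completion refer to the modules $\Hom(X,Y)$. Exact sequences of ind-objects split. Hence derived tensor products, truncations and K\"unneth spectral sequences for dg modules are constructed as they are over a field. An algebra is \emph{commutative} if its multiplication is unchanged by precomposing with the braiding. Its left, right and two-sided ideals then coincide.

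\subsection{Condensable algebras}\label{subsec:cond}
An algebra in $\cC$ is \emph{separable} if its multiplication splits as a map of bimodules. Its modules and bimodules are then semisimple and are retracts of free ones, and its ideals are generated by invariant central idempotents. So a condensable algebra has no proper non-zero ideals. The braided tensor product of two separable algebras is separable: nest one separability idempotent inside the other.

Let $B$ be condensable. A right $B$-module $Y$ with action $\mu$ is \emph{local} if $\mu\circ c_{B,Y}\circ c_{Y,B}=\mu$. Local modules form a braided fusion category $(\cC_B^0,\otimes_B)$, and the forgetful functor to $\cC$ is lax braided monoidal \cite{Par,KO,DMNO}. The largest local quotient $V_B$ of $V\otimes B$ satisfies
\begin{equation}\label{eq:adj}
\Hom_{\cC_B^0}(V_B,Y)=\Hom_\cC(V,Y).
\end{equation}
The invariants of a local module are the same in $\cC_B^0$ as in $\cC$.

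\subsection{The chain algebra}
Let $\beta=\coprod_n\beta_n$ be the braid groupoid, and let $\cB$ be the category of functors $M=(M_n)$ from $\beta$ to ind-objects. It is braided monoidal under Day convolution:
\[
(M\circledast M')_n=\bigoplus_{a+b=n}\Ind_{\beta_a\times\beta_b}^{\beta_n}(M_a\otimes M'_b).
\]
The braiding is $g\otimes u\mapsto g\tau_{a,b}^{-1}\otimes c(u)$, where $\tau_{a,b}$ is the crossing of a block of $a$ strands with a block of $b$ strands. The sequence $T=(V^{\otimes n})$ is a commutative algebra in $\cB$. We regard $V$ as its part of weight one.

Let $\Ch(M)$ be the normalised bar complex computing $\bigoplus_nH_*(\beta_n;M_n)$. For a complex $M$ we take the total complex. The shuffle map
\begin{equation}\label{eq:shuffle}
\Ch(M)\otimes\Ch(M')\longrightarrow\Ch(M\circledast M')
\end{equation}
is associative and unital. It is a quasi-isomorphism by Shapiro's lemma and the K\"unneth theorem.

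\begin{defn}
Put $A=A(V)=\Ch(T)$. This is a dg algebra with homology $H_*(V)$. Put $R=H_0(V)$, so that $Z=R^\inv$.
\end{defn}

The algebra $R$ is the free commutative algebra on $V$. The ring $Z$ is central in $H_*(V)$, because left and right multiplication by an invariant differ by conjugation by a block crossing. For condensable $B$, the morphism $V\to V_B$ induces a map $A(V)\to A(V_B)$ of dg algebras of ind-objects of $\cC$. The group $\Aut(B)$ acts on the target and fixes the image. This gives the maps in the Main Theorem.

\subsection{Stabilisation maps and the relative complex}\label{subsec:stab}

\begin{defn}
A \emph{stabilising system of height $h\geq 1$} for $V$ is a list $x=(x_1,\dots,x_r)$ of homogeneous elements of $Z$, of weights $1\leq a_j\leq h$, such that $R_h\subseteq\sum_jx_jR$.
\end{defn}

Given such a system, let $P=k[x_1,\dots,x_r]$ be the polynomial ring, and choose lifts $\tilde x_j\colon\one\to V^{\otimes a_j}$. Let $\cG$ be the groupoid of braids with strands coloured by $\{1,\dots,r\}$, where colour $j$ has weight $a_j$. Day convolution and $\Ch$ are defined for $\cG$ as for $\beta$. Let $\underline\one$ be the constant functor on $\cG$, and put $F=\Ch(\underline\one)$. We may regard $F$ as a dg algebra over $k$.

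Replacing each strand of colour $j$ by $a_j$ parallel strands gives a braided monoidal functor $\kappa\colon\cG\to\beta$. By naturality of the braiding, tensor products of the $\tilde x_j$ define a monoidal natural transformation $\underline\one\to T\circ\kappa$. This gives a map of dg algebras $F\to A$.

Consider the braids in which, for each $j$, the strands of colour $j$ lie in the $j$th of $r$ parallel planes. They form a monoidal subgroupoid of $\cG$, with exactly one morphism between any two rearrangements of a word. Its chain algebra $\tilde P$ gives maps of dg algebras
\[
P\xleftarrow{\ \simeq\ }\tilde P\longrightarrow F\longrightarrow A.
\]
So any left $A$-module $M$ defines an object of the derived category of $P$, and we put
\[
M/x=k\Lo_{\tilde P}M.
\]
This is the iterated mapping cone of $x_1,\dots,x_r$ on $M$. We call $A/x$ the \emph{relative complex}.

\begin{lem}\label{lem:finite}
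Let $M$ be a complex of graded $P$-modules in which every $H_i(M)$ has finite length. If $H_{i+r}(M/x)$ vanishes in weights $\geq w$, then so does $H_i(M)$.
\end{lem}
\begin{proof}
The part of top weight in $H_i(M)$ is killed by $x_1$. If it is non-zero, it therefore gives a non-zero part of larger weight in $H_{i+1}(M/x_1)$. The homology of $M/x_1$ again has finite length in each degree, so we may repeat this with $x_2,\dots,x_r$.
\end{proof}

We will use the following consequence of Cohen's calculation of the homology of free $E_2$-algebras \cite[III, Theorem 3.1]{CLM}.

\begin{thm}[Cohen]\label{thm:cohen}
The $P$-module $H_*(F)$ is free, with a homogeneous basis in which each class of degree $i$ involves at most $2i$ coloured points. If $r\geq 2$, then $H_i(F)\neq0$ for every $i$.
\end{thm}

Indeed, $H_*(F)$ is a free graded-commutative algebra. Its generators other than the $x_j$ are brackets and their Dyer--Lashof operations, of degree $n-1$ on $n\geq2$ points, and in odd characteristic also Bocksteins, of degree $n-2$ on $n\geq 6$ points. For $r\geq2$ there are non-zero brackets of every length.

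\section{Sketch of the proof}\label{sec:sketch}

The first task is to find enough stabilisation maps. For Hurwitz spaces they come from the pigeonhole principle. We use instead that an algebra in $\cC$ without invariants is nilpotent. This makes $R$ finite over $Z$, and identifies the points of $\Spec Z$ with condensable quotients of $R$.

To get the range we kill the $x_j$. In the relative complex they need not act as zero on homology, and estimating their nilpotence would give a slope depending on $r$. We therefore first kill them in a way that produces an \emph{algebra} $\bar A$, where they do act as zero. The arc complex gives a vanishing line for $\bar A$, and Cohen's theorem transfers it to $A/x$.

It remains to find the homology near each point $(B,\varphi)$. By Nakayama's lemma this is controlled by $B\Lo_AB$. We show that this complex is a tensor algebra over the separable algebra $B\otimes B$, so semisimplicity computes its homology. Only the local part $V_B$ of $V\otimes B$ survives. Hence $A(V)$ and $A(V_B)$ agree near that point.

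\section{Homology in degree zero}\label{sec:zero}

The next two lemmas are proved in the appendix. The first is a version for fusion categories of theorems of Bergman--Isaacs \cite{BI} and Bahturin--Linchenko \cite{BL}. The second follows from work of Coulembier, Stroi\'nski and Tubbenhauer \cite{CST}, but our case has a short proof.

\begin{lem}\label{lem:nil}
Let $I$ be an ind-object with an associative, non-unital multiplication. If $I^\inv=0$, then $I^N=0$.
\end{lem}

\begin{lem}\label{lem:simple}
A non-zero commutative algebra in $\cC$ with no proper non-zero ideals is separable.
\end{lem}

\begin{coro}\label{coro:local}
A commutative algebra $Q$ in $\cC$ with $Q^\inv=k$ has a unique maximal ideal $J$. Moreover $J^N=0$ and $Q/J$ is condensable.
\end{coro}
\begin{proof}
An ideal is proper if and only if it has no invariants. By semisimplicity the sum $J$ of all such ideals has no invariants. Now apply the two lemmas.
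\end{proof}

\begin{prop}\label{prop:noether}
The ring $Z$ is generated in weights at most $N$. A minimal set of homogeneous generators is a stabilising system of height $N$.
\end{prop}
\begin{proof}
The algebra $R_+/Z_+R$ has no invariants, and $R$ is generated in weight one. So Lemma \ref{lem:nil} gives $R_N=\sum_{a=1}^NZ_aR_{N-a}$. It follows that $R_n=\sum_{a=1}^NZ_aR_{n-a}$ for all $n\geq N$. Taking invariants gives the first claim, and the second follows.
\end{proof}

A morphism $\varphi\colon V\to B$ to a condensable algebra extends to an algebra map $R\to B$. Let $y(B,\varphi)$ be the kernel of the resulting map $Z\to B^\inv=k$. Let $U_B\subseteq\Hom(V,B)$ be the Zariski open set of those $\varphi$ which generate $B$. We call the ideal $Z_+$ the \emph{origin}.

\begin{prop}\label{prop:points}
The assignment $(B,\varphi)\mapsto y(B,\varphi)$ is a bijection from isomorphism classes of pairs with $\varphi\in U_B$ to maximal ideals of $Z$. Up to isomorphism only finitely many $B$ have $U_B\neq\varnothing$. The Krull dimension of $Z$ is $m(V)$.
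\end{prop}
\begin{proof}
Let $y$ be a maximal ideal. The algebra $R/yR$ has invariants $k$, and as an object it is a quotient of $\bigoplus_{n<N}R_n$. By Corollary \ref{coro:local} it has exactly one condensable quotient. This proves the bijection.

It also shows that these quotients have only finitely many underlying objects. The associative multiplications on a fixed object form an affine scheme of finite type, on which the automorphism group of the object acts. At a separable multiplication the second Hochschild cohomology vanishes. So the orbit map is surjective on tangent spaces, and the orbit is open. There are only finitely many open orbits.

For any condensable $B$, the map $\Hom(V,B)\to\Spec Z$ is algebraic and compatible with scaling. If $\varphi$ maps to the origin, then it kills $R_N$. The ideal $\varphi(V)B$ is then nilpotent, so $\varphi=0$. Hence the map is finite, and $\dim\Hom(V,B)\leq\dim Z$. Finitely many of these maps cover $\Spec Z$, so equality holds for some $B$ with $U_B\neq\varnothing$.
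\end{proof}

\section{A resolution and its spectral sequence}\label{sec:ss}

This section and the next do not use the hypothesis on global dimension, so they also apply to the categories $\cC_B^0$.

Let $\Lambda,\Lambda'$ be commutative algebras in one of our braided categories, and let $\lambda\colon U\to\Lambda$ and $\rho\colon U\to\Lambda'$ be morphisms. Put
\[
K(\Lambda,U,\Lambda')=\bigoplus_{p\geq0}K_p,\qquad K_p=\Lambda\otimes U^{\otimes p}\otimes\Lambda'.
\]
We regard this as the braided tensor product of three algebras, the middle one being the tensor algebra of $U$. It is also the tensor algebra of the bimodule $K_1$ over $K_0$. Multiplying $U$ into $\Lambda$ by $\lambda$, or into $\Lambda'$ by $\rho$, gives two maps $K_1\to K_0$. Both are bimodule maps, since the multiplication of a commutative algebra is an algebra map. Their difference $\partial$ extends by the Leibniz rule and makes $K(\Lambda,U,\Lambda')$ a dg algebra, with $K_p$ in degree $p$. In $\cB$ we use $\circledast$, the inclusion $V\to T$ and the zero map $V\to\one$.

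\begin{lem}\label{lem:arc}
The augmentation $K(\one,V,T)\to\one$ and the multiplication $K(T,V,T)\to T$ are quasi-isomorphisms.
\end{lem}
\begin{proof}
In weight $n$ and degree $p$, the first complex is
\[
\Ind_{\beta_{n-p}}^{\beta_n}V^{\otimes n}\cong k[\beta_n/\beta_{n-p}]\otimes V^{\otimes n},\qquad g\otimes v\mapsto g\beta_{n-p}\otimes gv,
\]
where $\beta_{n-p}$ braids the last $n-p$ strands. The $j$th term of the differential moves the $j$th factor to position $p$ and merges it into $T$. On the right-hand side it is the identity of $V^{\otimes n}$ tensored with
\begin{equation}\label{eq:face}
g\beta_{n-p}\longmapsto g\sigma_j^{-1}\cdots\sigma_{p-1}^{-1}\beta_{n-p+1}.
\end{equation}

Now consider the arc complex of a disc with $n$ punctures. A $(p-1)$-simplex is an isotopy class of $p$ arcs which join a fixed boundary point to distinct punctures and are otherwise disjoint. The arcs are ordered as they leave the boundary. Let $\alpha_1,\dots,\alpha_n$ be the straight arcs, with the boundary point placed so that $\sigma_l^{-1}\alpha_l=\alpha_{l+1}$. The group $\beta_n$ is transitive on $(p-1)$-simplices, and $(\alpha_1,\dots,\alpha_p)$ has stabiliser $\beta_{n-p}$. Omitting the $j$th arc is the map \eqref{eq:face}. So our complex is $V^{\otimes n}$ tensored with the augmented chains of the arc complex. That complex is contractible for $n\geq1$, by a theorem of Damiolini \cite{Dam}; see also \cite[\S3]{HV}.

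For the second map, filter the source by the weight of the left-hand factor and the target by weight. The map on graded pieces is $T_a\circledast K(\one,V,T)\to T_a$, which is a quasi-isomorphism. The filtrations are finite in each weight.
\end{proof}

\begin{prop}\label{prop:ss}
Let $M$ be a right and $M'$ a left $A$-module, with homology bounded below. There is a natural spectral sequence
\[
E^1_{p,q}=\bigoplus_{s+t=q}H_s(M)\otimes V^{\otimes p}\otimes H_t(M')\quad\Rightarrow\quad H_{p+q}(M\Lo_AM'),
\]
whose first page is the complex $H_*(M)\otimes_RK(R,V,R)\otimes_RH_*(M')$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:arc}, the $A$-bimodule $\mathcal K=\Ch K(T,V,T)$ is quasi-isomorphic to $A$. Filter it by $p$. By \eqref{eq:shuffle} the $p$th graded piece is equivalent to the free bimodule $A\otimes V^{\otimes p}[p]\otimes A$. Take the spectral sequence of $M\Lo_A\mathcal K\Lo_AM'$. Its first differential is determined on the generators $V^{\otimes p}$, which lie in zeroth group homology. Taking coinvariants is a braided monoidal functor, and it sends $K(T,V,T)$ to $K(R,V,R)$.
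\end{proof}

\section{The connectivity of the relative complex}\label{sec:conn}

\begin{thm}\label{thm:range}
Let $x$ be a stabilising system of height $h$. Then $H_i(A/x)$ vanishes in weights $n\geq h(2i+1)$, and each $H_i(V)$ is finitely generated over $P$.
\end{thm}

We first study the right $A$-module $\bar A=k\Lo_FA$. Let $L$ be the graded vector space with basis $x_1,\dots,x_r$.

\begin{lem}\label{lem:algebra}
The module $\bar A$ is equivalent to a dg algebra under $A$ in which every $x_j$ is a boundary. It has an increasing filtration with graded pieces equivalent to $L^{\otimes p}[p]\otimes A$, for $p\geq0$.
\end{lem}
\begin{proof}
Let $E_0\subset\underline\one$ be the part supported on the one-letter words of $\cG$. At a word of length $n$, the complex $K(\one,E_0,\underline\one)$ is the augmented chain complex of the arc complex, exactly as in Lemma \ref{lem:arc}. So the right $F$-module $\bar F=\Ch K(\one,E_0,\underline\one)$ is equivalent to $k$. Its graded pieces are equivalent to $L^{\otimes p}[p]\otimes F$.

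Left Kan extension $\kappa_!$ is braided monoidal, and \S\ref{subsec:stab} gives an algebra map $\kappa_!\underline\one\to T$. Put $E=\kappa_!E_0$. This is the sum of the regular representations of the groups $\beta_{a_j}$, and the map $E\to T$ sends their generators to the $\tilde x_j$. We obtain a map of filtered right $A$-modules
\[
\bar F\Lo_FA\longrightarrow\Ch K(\one,E,T).
\]
By \eqref{eq:shuffle}, it identifies the $p$th graded pieces of both sides with $L^{\otimes p}[p]\otimes A$. So it is a quasi-isomorphism. The target is a dg algebra under $A$, in which the $j$th generator of $E$ has boundary $-\tilde x_j$.
\end{proof}

\begin{lem}\label{lem:Abar}
The object $H_i(\bar A)$ is concentrated in weights at most $(h+1)i+h-1$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:algebra}, the action of $R$ on $H_*(\bar A)$ factors through $R/(x_1,\dots,x_r)$. So $R_h$ acts as zero. The filtration in that lemma shows that $H_i(\bar A\Lo_A\one)$ is a subquotient of $L^{\otimes i}$, and so has weights at most $hi$.

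We induct on $i$, using the spectral sequence
\[
E^1_{p,q}=H_q(\bar A)\otimes V^{\otimes p}\quad\Rightarrow\quad H_{p+q}(\bar A\Lo_A\one).
\]
Here $E^2_{0,i}=H_i(\bar A)/H_i(\bar A)R_+$. The later differentials into this position come from subquotients of $E^1_{p,i+1-p}$ with $p\geq2$. By induction these have weights at most
\[
(h+1)(i+1-p)+h-1+p\leq(h+1)i.
\]
The weights of $E^\infty_{0,i}$ are at most $hi$. So $H_i(\bar A)$ is generated over $R$ in weights at most $(h+1)i$. Since $R_h$ acts as zero, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
We have $A/x\simeq(F/x)\Lo_FA$, where $F/x=k\Lo_{\tilde P}F$. By Theorem \ref{thm:cohen}, $H_j(F/x)$ has weights at most $2hj$. Filter the right $F$-module $F/x$ by weight. Then $F$ acts on the graded pieces through $k$. So $H_i(A/x)$ is isomorphic to a subquotient of
\[
\bigoplus_{j=0}^i H_j(F/x)\otimes H_{i-j}(\bar A).
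\]
By Lemma \ref{lem:Abar}, the weights here are at most $2hj+(h+1)(i-j)+h-1\leq 2hi+h-1$.

Braid groups have finite classifying spaces, so it follows that each $H_i(A/x)$ has finite length. Suppose that $H_q(V)$ is finitely generated over $P$ for $q<i$. Then $\Tor^P_p(k,H_q(V))$ has finite length for such $q$. The spectral sequence $\Tor^P_p(k,H_q(V))\Rightarrow H_{p+q}(A/x)$ now shows that $k\otimes_PH_i(V)$ has finite length. By the graded Nakayama lemma, $H_i(V)$ is finitely generated.
\end{proof}

\begin{rmk}
If $r=0$ then $\bar A=A$, and Lemma \ref{lem:Abar} is the vanishing range of \cite{ES}. For the odd line in characteristic $\neq2$ we may take $h=2$. This gives vanishing with sign coefficients for $i\leq\frac{n-2}{3}$, matching the range for oriented configuration spaces in \cite{Pal}.
\end{rmk}

\section{Condensation}\label{sec:cond}

From now on $x$ is a minimal set of homogeneous generators of $Z$. Let $B$ be condensable and let $\varphi\in U_B$. Write
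\[
W=V_B,\qquad A'=A(W),\qquad R'=H_0(W),\qquad Z'=Z(W).
\]
The map $R_n\otimes B\to R'_n$ is surjective. So the image of $x$ in $Z'$ is a stabilising system of height $N$ for $W$, and Theorem \ref{thm:range} applies to $A'$. In particular $Z'$ and all $H_i(W)$ are finitely generated over $P$.

By \eqref{eq:adj}, $\varphi$ extends to a morphism $\varphi'\colon W\to B$. This gives maps of dg algebras $A\to A'\to B$, and hence maximal ideals $y\subset Z$ and $y'\subset Z'$. The map to $B$ does not preserve weight, so in this section we forget the weight grading.

\subsection{Two-sided bar constructions}
Form $K(B,V,B)$ with $\lambda=\rho=\varphi$.

\begin{lem}\label{lem:key}
The natural map $K(B,V,B)\to\bigoplus_pW^{\otimes p}[p]$ is a quasi-isomorphism, where the target has zero differential.
\end{lem}
\begin{proof}
Put $S=K_0=B\otimes B$, which is a separable algebra, and $M=K_1$. Let $J$ be the kernel of the algebra map $S\to B$ given by multiplication. Then $S=B\times J$ as algebras.

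The image of $\partial\colon M\to S$ is an ideal contained in $J$. The two algebra maps $B\rightrightarrows S/\partial M$ agree on $\varphi(V)$, and hence are equal, because $\varphi$ generates $B$. Since $J$ is generated by the difference of the two inclusions $B\rightrightarrows S$, we get $\partial M=J$.

By semisimplicity there is a splitting of bimodules $M=M_0\oplus M_1$, where $M_0=\ker\partial$ and $\partial$ maps $M_1$ isomorphically to $J$. The tensor algebra of $M_1$ over $S$ is the complex
\[
\Theta=\bigl(S\hookleftarrow J\xleftarrow{\,0\,}J\xleftarrow{\,1\,}J\xleftarrow{\,0\,}\cdots\bigr).
\]
The map $\Theta\to B$ is a homotopy equivalence of complexes of $S$-bimodules. Sorting tensors by the number $p$ of factors from $M_0$ gives an isomorphism of complexes
\[
K(B,V,B)=\bigoplus_{p\geq0}\Theta\otimes_SM_0[1]\otimes_S\Theta\otimes_S\cdots\otimes_SM_0[1]\otimes_S\Theta.
\]
We may replace each $\Theta$ by $B$. So $K(B,V,B)$ maps quasi-isomorphically to the tensor algebra over $B$ of $B\otimes_SM_0\otimes_SB=B\otimes_SM\otimes_SB$, with zero differential.

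It remains to identify this bimodule. We have $Y:=M\otimes_SB\cong V\otimes B$ as a right $B$-module. Let $\mu$ be its right action. By the definition of the braided tensor product, the two factors of $S$ act on the left of $Y$ by $\mu\circ c_{Y,B}^{-1}$ and by $\mu\circ c_{B,Y}$. The object $B\otimes_SY$ is the coequaliser of these two maps. This is the largest local quotient of $Y$, which is $W$.
\end{proof}

\begin{coro}\label{coro:bar}
The map $B\Lo_AB\to B\Lo_{A'}B$ is a quasi-isomorphism, where both sides are formed in ind-objects of $\cC$.
\end{coro}
\begin{proof}
For the source, the spectral sequence of Proposition \ref{prop:ss} has a single row, which is $K(B,V,B)$. Let $\mathcal K'$ be the filtered resolution of $A'$ from the same proposition, constructed in $\cC_B^0$. The forgetful functor is lax braided monoidal, so there is a filtered map $\mathcal K\to\mathcal K'$ over $A\to A'$. The $p$th graded piece of $\mathcal K'$ is equivalent to $A'\otimes_BW^{\otimes p}[p]\otimes_BA'$. Since $B$ is separable, this is a retract of a free $A'$-bimodule formed in $\cC$. So the spectral sequence for the target also has a single row. That row is the complex $K$ formed in $\cC_B^0$ from $W$ and two copies of the unit, with $\lambda=\rho=\varphi'$. It is $\bigoplus_pW^{\otimes p}[p]$ with zero differential. The map between the two rows is that of Lemma \ref{lem:key}.
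\end{proof}

\subsection{Comparison of completions}

\begin{thm}\label{thm:local}
The map $H_i(V)^\wedge_y\to H_i(W)^\wedge_{y'}$ is an isomorphism for all $i$.
\end{thm}
\begin{proof}
Let $\mathfrak m\subset P$ be the preimage of $y$. Let $Q$ be the cone of the map of right $A'$-modules $B\Lo_AA'\to B$.

\emph{Step 1: each $H_i(Q)$ has finite length and is killed by a power of $\mathfrak m$.} By Proposition \ref{prop:ss}, $H_i(B\Lo_AA')$ is finitely generated over $P$, acting on the right. Consider the K\"unneth spectral sequence
\[
\Tor^{H_*(V)}(B,H_*(W))\quad\Rightarrow\quad H_*(B\Lo_AA').
\]
Elements of $P$ are central in both $H_*(V)$ and $H_*(W)$, so they act on these Tor groups as they act on $B$. Hence $\mathfrak m$ acts as zero on them. The resulting filtration is finite in each degree, which proves the claim.

So $H_*(Q)$ is a direct sum of $H_*(W)$-modules, one supported at each of the finitely many points of $\Spec Z'$ above $y$.

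\emph{Step 2: the summand at $y'$ is zero.} By Corollary \ref{coro:bar}, we have $Q\Lo_{A'}B\simeq0$. So the K\"unneth spectral sequence starting from $\Tor^{H_*(W)}(H_*(Q),B)$ converges to zero. By centrality, the summands at points other than $y'$ contribute nothing to it. Suppose that the summand at $y'$ is non-zero, and let $Y$ be its part of lowest degree. Then $Y\otimes_{R'}B$ survives, and so it is zero. But by Corollary \ref{coro:local}, applied to $R'/y'R'$, the kernel of $R'\to B$ acts nilpotently on $Y$. Hence $Y=0$, a contradiction.

\emph{Step 3: removing the other points.} Choose $s\in Z'$ with value $1$ at $y'$ and value $0$ at the other points above $y$. Let $A''$ be the telescope of right multiplication on $A'$ by a cycle representing $s$. It is a left $A'$-module with homology $H_*(W)[s^{-1}]$. By Step 2, $Q\Lo_{A'}A''\simeq0$. As $s$ acts on $B$ by the identity, this says that $B\to B\Lo_AA''$ is a quasi-isomorphism. So the cone $\Gamma$ of $A\to A''$ satisfies
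\begin{equation}\label{eq:Gamma}
B\Lo_A\Gamma\simeq0.
\end{equation}

\emph{Step 4: completion.} Consider the right $A$-module $M=(P/\mathfrak m)\Lo_{\tilde P}A$. Each $H_i(M)$ has finite length and is killed by a power of $y$, by finite generation and the K\"unneth spectral sequence. By Corollary \ref{coro:local}, applied to $R/yR$, it has a finite filtration whose quotients are $B$-modules. These are retracts of free $B$-modules. So \eqref{eq:Gamma} gives $H_i(M)\Lo_A\Gamma\simeq0$ for all $i$. Both $M$ and $\Gamma$ have homology bounded below, so the Postnikov filtration of $M$ gives
\[
(P/\mathfrak m)\Lo_{\tilde P}\Gamma\simeq M\Lo_A\Gamma\simeq0.
\]
Therefore $A\to A''$ becomes an equivalence after derived $\mathfrak m$-adic completion. For a finitely generated module over a Noetherian $P$-algebra, derived completion is ordinary completion \cite{GM}. This applies to all the homology groups of $A$ and of $A''$. So
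\[
H_i(V)^\wedge_y=H_i(V)^\wedge_{\mathfrak m}\cong\bigl(H_i(W)[s^{-1}]\bigr)^\wedge_{\mathfrak m}=H_i(W)^\wedge_{y'}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Part (a) follows from Proposition \ref{prop:noether} and Theorem \ref{thm:range}. Part (b) is Proposition \ref{prop:points} together with Theorem \ref{thm:local}.

\subsection{Stability}
Call a condensable algebra $B$ \emph{isolated} if it is generated by a non-zero morphism $\varphi\colon V\to B$, and $\dim\Hom(V,B')=1$ for every condensable $B'\supseteq B$. Then $\Aut(B)$ embeds in $k^\times$ by its character $\chi$ on $\Hom(V,B)$. Let $O_B\subset\Spec Z$ be the set of points $y(B,t\varphi)$ with $t\in k^\times$.

\begin{lem}\label{lem:isolated}
Let $B$ be isolated. Then $\Aut(B)$ is finite, and the $Z$-module $H_i(V_B)$ is supported on $O_B$ together with the origin. The map $H_i(V)\to H_i(V_B)^{\Aut(B)}$ is an isomorphism after completion at any point of $O_B$.
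\end{lem}
\begin{proof}
We use the notation of section \ref{sec:cond}. By Corollary \ref{coro:local}, a maximal ideal of $Z'$ comes from a surjection $R'\to B'$ onto a condensable algebra in $\cC$. This is injective on $R'_0=B$. Its restriction to $V$ must be $t\varphi$ for some $t\in k$, since $B$ is isolated. As $B$ and $V$ generate $R'$, we get $B'=B$. By \eqref{eq:adj} there is a unique $u\in W^\inv=Z'_1$ with $\varphi'(u)=1$, and its value at this point is $t$. So the closed points of $\Spec Z'$ are distinct points $y'_t$ indexed by $t\in k$.

The point $y'_0$ lies over the origin, and $y'_t$ lies over $y(B,t\varphi)$. By Proposition \ref{prop:points}, the group $\Aut(B)$ permutes the fibre over each $y\in O_B$ simply transitively. This fibre is finite, since $Z'$ is finite over $Z$. Therefore
\[
\bigl(H_i(W)^{\Aut(B)}\bigr)^\wedge_y=\Bigl(\bigoplus_{y'\mapsto y}H_i(W)^\wedge_{y'}\Bigr)^{\Aut(B)}
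\]
projects isomorphically onto any one summand. Now apply Theorem \ref{thm:local}.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Since $m(V)\leq1$, every $B$ in the sum is isolated. By Proposition \ref{prop:points} there are finitely many of them, and the sets $O_B$ partition the closed points of $\Spec Z$ other than the origin. Let $\Gamma$ be the cone of the map of graded left $A$-modules
\[
A\longrightarrow\bigoplus_BA(V_B)^{\Aut(B)}.
\]
Taking invariants here is passage to a direct summand, since $\Aut(B)\subset k^\times$ has order invertible in $k$. Each $H_i(\Gamma)$ is finitely generated over $Z$. By Lemma \ref{lem:isolated} it is supported at the origin, so it has finite length. By Theorem \ref{thm:range}, applied to $V$ and to each $V_B$, the object $H_j(\Gamma/x)$ vanishes in weights $\geq N(2j+1)$. By Lemma \ref{lem:finite}, both $H_i(\Gamma)$ and $H_{i+1}(\Gamma)$ vanish in weights $\geq N(2i+2r+3)$. This proves the isomorphism.

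For periodicity, let $u\in Z(V_B)$ be as in the last proof, and take instead the cone $\Gamma$ of right multiplication by $u$ on $A(V_B)$. The element $u$ vanishes only at $y'_0$, so each $H_i(\Gamma)$ has finite length. As $u$ has weight one, $\Gamma/x$ satisfies the same bound as before. So $u$ is an isomorphism from weight $n$ to weight $n+1$ in the stated range. Finally $u^{|\Aut(B)|}$ is fixed by $\Aut(B)$.
\end{proof}

If $V_B\cong B$, then $\gamma\in\Aut(B)$ acts on $V_B^{\otimes n}\cong B$ by $\chi(\gamma)^{-n}\gamma$, and $\beta_n$ acts trivially. This gives the formula in Remark \ref{rmk:explicit}.

\subsection{Growth}
\begin{proof}[Proof of \textup{(d)}]
Put $m=m(V)=\dim Z$. By the Hilbert--Serre theorem it is enough to show that the support of $H_i(V)$ has dimension $m$. The proof of Proposition \ref{prop:points} gives a $B$ for which $U_B$ and its image in $\Spec Z$ both have dimension $m$. We show that this image lies in the support.

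Let $\varphi\in U_B$. By \eqref{eq:adj}, the unit $B$ of $\cC_B^0$ has multiplicity $m$ in $W=V_B$, and $\varphi'$ factors through the projection $W\to B^{\oplus m}$. This projection splits, so it induces surjections
\[
Z'\to Z(B^{\oplus m})=k[t_1,\dots,t_m]\qquad\text{and}\qquad H_i(W)\to H_i(B^{\oplus m}).
\]
The ideal $y'$ is the preimage of a maximal ideal of $k[t_1,\dots,t_m]$. The module $H_i(B^{\oplus m})$ is $B$ tensored with the homology of the groupoid of $m$-coloured braids. By Theorem \ref{thm:cohen} it is non-zero and free over $k[t_1,\dots,t_m]$. Hence $H_i(W)^\wedge_{y'}\neq0$, and Theorem \ref{thm:local} gives $H_i(V)^\wedge_y\neq0$.
\end{proof}

\section{Corollaries}\label{sec:coro}

\subsection{Quantum representations for $SU(2)$}
We use the classification of Kirillov and Ostrik \cite{KO}; see also \cite[\S6]{DMNO}. Up to isomorphism the condensable algebras in $SU(2)_\ell$ are $V_0$, the algebra $V_0\oplus V_\ell$ when $4\mid\ell$, and the following two.
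\begin{itemize}
\item Type $E_6$, with $\ell=10$ and $B=V_0\oplus V_6$. The other simple local modules are $V_3\oplus V_7$ and $V_4\oplus V_{10}$.
\item Type $E_8$, with $\ell=28$ and $B=V_0\oplus V_{10}\oplus V_{18}\oplus V_{28}$. The other simple local module is $V_6\oplus V_{12}\oplus V_{16}\oplus V_{22}$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{coro:A}]
By this list, $m(V_j)=0$ outside the three stated cases. In those cases $m(V_j)=1$. The sum in (c) is then non-empty by Proposition \ref{prop:points}, so it has one term, indexed by the exceptional algebra $B$. No other simple local module contains $V_j$, so $(V_j)_B\cong B$ by \eqref{eq:adj}.

We check that $\Aut(B)$ is trivial. Since $B$ has no proper non-zero ideals, neither does $B_{[0]}$. So $B_{[0]}$ is condensable by Lemma \ref{lem:simple}. For the same reason $B_{[1]}B_{[-1]}=B_{[0]}$. Hence $B_{[1]}$ is an invertible $B_{[0]}$-module, and $d(B_{[1]})=d(B_{[0]})$. If $\Aut(B)\neq1$ then $B_{[0]}\neq B$, so the list gives $d(B_{[0]})\leq2$. But $V_j\subseteq B_{[1]}$ and $d(V_j)>2$.

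Finally, for $n\geq2$ the group $\beta_n$ has the rational homology of a circle \cite{Arn}. The result follows from Remark \ref{rmk:explicit}.
\end{proof}

\subsection{Twisted Hurwitz spaces}
Here $\cC$ is the category of Yetter--Drinfeld modules over $G$, so $D=N=|G|^2$. The braiding is $v\otimes w\mapsto gw\otimes v$ for $v$ in the $g$-component.

\begin{proof}[Proof of Corollary \ref{coro:B}]
The subgroup generated by a tuple is invariant under braiding. So the generating tuples define a dg ideal $I\subseteq A$ which is a direct summand as a complex, and $H_*(I)$ is an ideal of $H_*(V)$. We first find its completion at a point $y=y(B,\varphi)$ other than the origin.

The identity component $B(1)$ is a commutative $G$-algebra. It has no proper non-zero $G$-stable ideal, since such an ideal would generate a proper ideal of $B$. So it is reduced, and $G$ permutes its primitive idempotents transitively.

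Suppose that $B(1)\neq k$. For $w\in V_B(g)$ and $b\in B(1)$, locality says that $wb=w(gb)$. So for a primitive idempotent $e$ we have $V_B(g)e=0$ unless $g$ fixes $e$. No such $e$ is fixed by all of $G$, and these idempotents sum to $1$. Hence $V^{\otimes n}_{\mathrm{gen}}\to V_B^{\otimes n}$ is zero. Theorem \ref{thm:local} gives $H_i(I)^\wedge_y=0$.

Suppose instead that $B(1)=k$. The elements $b\in B(g)$ with $bB(g^{-1})=0$ span a proper ideal, so every non-zero homogeneous element is invertible. The support of $B$ is then a subgroup containing $c$. So $B$ is a twisted group algebra of $G$, and commutativity says that $G$ acts by conjugation. Conversely, every such algebra containing $V$ is generated by $V$, and is condensable by Lemma \ref{lem:simple}. Every $B$-module $Y$ equals $Y(1)\otimes B$, and locality forces $G$ to act trivially on $Y(1)$. So local modules are sums of copies of $B$. Since $\dim\Hom(V,B)=1$, it follows that $B$ is isolated and that $V_B\cong B$. The ideal $H_0(I)$ maps onto $B$, so it contains an invariant which is non-zero at $y$. Thus $H_i(I)^\wedge_y=H_i(V)^\wedge_y$.

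By Lemma \ref{lem:isolated}, the cone $\Gamma$ of
\[
I\longrightarrow\bigoplus_BA(V_B)^{\Aut(B)}
\]
therefore has homology of finite length in each degree. The sum is over the twisted group algebras containing $V$.

For the range, let $G'\leq G$ be a subgroup. Let $V|_{G'}=\bigoplus_{g\in G'}V(g)$, a Yetter--Drinfeld module over $G'$. Projection gives a surjection of dg algebras $A\to A(V|_{G'})$, which carries $x$ to a stabilising system of height $N$. Let $I_{G'}\subseteq A(V|_{G'})$ be the ideal of tuples generating $G'$. The left $A$-module $A(V|_{G'})/I_{G'}$ has a finite filtration whose quotients are the $I_{G''}$ for proper subgroups $G''<G'$. By Theorem \ref{thm:range} and induction on $|G'|$, the space $H_j(I_{G'}/x)$ vanishes in weights $\geq N(2j+2\log_2|G'|+1)$. Taking $G'=G$ gives the same bound for $\Gamma/x$. Lemma \ref{lem:finite} and Remark \ref{rmk:explicit} now finish the proof.
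\end{proof}

\appendix
\section{Two lemmas on fusion categories}

\subsection{Nilpotence}
The argument imitates the theory of slopes of vector bundles. A \emph{pair} is an object $M\in\cC$ together with subobjects $U(X)\subseteq M\otimes X$, natural in $X\in\cC$. If $M\neq0$, its \emph{density} is
\[
\frac1{d(M)}\sum_Xd(X)\,d(U(X))\ \leq\ D.
\]
Subobjects and quotients of $M$ become pairs by taking intersections and images. The sum above is then additive in short exact sequences. For $Y\in\cC$ we make $M\otimes Y$ a pair using the subobjects $U(Y\otimes X)$. If $Y\neq 0$, it has the same density as $M$, by \eqref{eq:regular}. Call a pair \emph{$\lambda$-dense} if all its non-zero quotients have density at least $\lambda$. By additivity, a direct sum of $\lambda$-dense pairs is $\lambda$-dense.

\begin{lem}\label{lem:dense}
If $M$ is $\lambda$-dense, then so is $M\otimes Y$ for every $Y\in\cC$.
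\end{lem}
\begin{proof}
Assume that $M\neq0$. The non-zero quotients of the pairs $M\otimes Y$ with $Y$ simple have bounded length, so only finitely many densities occur among them. Let $\nu$ be the least, attained by $M\otimes Y\to Q$. By taking direct sums, $M\otimes Y'$ is $\nu$-dense for every $Y'\in\cC$. So it is enough to show that $\nu\geq\lambda$.

The pair $Q\otimes Y^*$ is a quotient of $M\otimes Y\otimes Y^*$, so it is $\nu$-dense. Its own density is $\nu$. By additivity, its non-zero subobjects have density at most $\nu$. The adjoint map $M\to M\otimes Y\otimes Y^*\to Q\otimes Y^*$ is non-zero, and it respects the subobjects $U(X)$ by naturality. Its image has density at least $\lambda$ as a quotient of $M$. Its density as a subobject of $Q\otimes Y^*$ is at least as large. Hence $\lambda\leq\nu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nil}]
Let $M$ be a subobject of finite length in the unital algebra $\one\oplus I$. Make it a pair by letting $U_M(X)$ be the common kernel of the maps
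\[
M\otimes X\xrightarrow{1\otimes f}M\otimes I\longrightarrow I,\qquad f\in\Hom(X,I).
\]
Since $I^\inv=0$, we have $U_M(\one)=M$. In particular $M=\one$ is $1$-dense.

Suppose that $M$ is $\lambda$-dense, and let $Y\subseteq I$ have finite length. We claim that the product $MY$ is $(\lambda+1)$-dense. By associativity, the surjection $M\otimes Y\to MY$ carries $U_M(Y\otimes X)$ into $U_{MY}(X)$. For $X=\one$ it carries $U_M(Y)$ to zero, whereas $U_{MY}(\one)=MY$. So the density of a non-zero quotient of $MY$ exceeds its density as a quotient of $M\otimes Y$ by at least $1$. The claim follows from Lemma \ref{lem:dense}.

Thus any product of $N$ subobjects of $I$ of finite length is $(N+1)$-dense. Since $N+1>D$, it is zero.
\end{proof}

\subsection{Separability}
\begin{proof}[Proof of Lemma \ref{lem:simple}]
Call the algebra $B$. In a fusion category of non-zero global dimension, an algebra is separable if and only if its category of right modules is semisimple \cite[\S\S2.5--2.6]{DSS}; for characteristic zero see also \cite[Proposition 2.7]{DMNO}. So we must show that every right $B$-module in $\cC$ is projective.

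By commutativity, $B$ is a simple right module. The exact functor $\Hom_\cC(-,\one)$ on modules is represented by the dual $B^*$, which is therefore injective. A projection $B\to\one$ gives a non-zero module map $B\to B^*$. This is injective by simplicity, and is an isomorphism by comparing lengths. So $B$ is injective. If $M$ is a non-zero module, then $\Hom_B(B,X\otimes M)=(X\otimes M)^\inv$ is non-zero for some simple $X$. Then $B$ embeds in $X\otimes M$, and so is a direct summand of it.

Let $p(M)$ be the Frobenius--Perron dimension of a maximal projective summand of $M$. This is additive, by the Krull--Schmidt theorem. Put $f(M)=\sum_Xd(X)\,p(X\otimes M)$. If $M$ is projective then so is $X\otimes M$, and $f(M)=D\,p(M)$. By the last paragraph, $f(M)>0$ for every $M\neq0$. Hence $f(M)\geq D\,p(M)$ for all $M$, with equality only if $M$ is projective.

On the other hand, \eqref{eq:regular} gives $f(Y\otimes M)=d(Y)f(M)$. Summing over simple $Y$, we get
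\[
\sum_Yd(Y)\,f(Y\otimes M)=D\,f(M)=\sum_Yd(Y)\,D\,p(Y\otimes M).
\]
So equality holds term by term. Taking $Y=\one$ shows that $M$ is projective.
\end{proof}

\begin{thebibliography}{DMNO}
\bibitem[AG]{AG} N. Andruskiewitsch and M. Gra\~na, \emph{From racks to pointed Hopf algebras}, Adv. Math. 178 (2003).
\bibitem[Arn]{Arn} V. I. Arnol'd, \emph{On some topological invariants of algebraic functions}, Trudy Moskov. Mat. Ob\v s\v c. 21 (1970).
\bibitem[BL]{BL} Yu. Bahturin and V. Linchenko, \emph{Identities of algebras with actions of Hopf algebras}, J. Algebra 202 (1998).
\bibitem[BI]{BI} G. Bergman and I. M. Isaacs, \emph{Rings with fixed-point-free group actions}, Proc. London Math. Soc. 27 (1973).
\bibitem[BM]{BM} A. Bianchi and J. Miller, \emph{Polynomial stability of the homology of Hurwitz spaces}, arXiv:2303.11194.
\bibitem[CLM]{CLM} F. Cohen, T. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.
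\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.
\bibitem[Dam]{Dam} C. Damiolini, \emph{The braid group and the arc complex}, Master's thesis, Leiden, 2013.
\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).
\bibitem[DSS]{DSS} C. Douglas, C. Schommer-Pries and N. Snyder, \emph{Dualizable tensor categories}, Mem. Amer. Math. Soc. 268 (2020).
\bibitem[EL]{EL} J. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.
\bibitem[ES]{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.
\bibitem[ETW]{ETW} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
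\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.
\bibitem[EG]{EG} P. Etingof and M. Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra 177 (2003).
\bibitem[GM]{GM} J. Greenlees and J. P. May, \emph{Derived functors of $I$-adic completion and local homology}, J. Algebra 149 (1992).
\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).
\bibitem[KO]{KO} A. Kirillov, Jr. and V. Ostrik, \emph{On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories}, Adv. Math. 171 (2002).
\bibitem[LL1]{LL1} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.
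\bibitem[LL2]{LL2} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[LL3]{LL3} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.
\bibitem[Ma1]{Ma1} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb{F}_q[t]$}, arXiv:2606.26440.
\bibitem[Ma2]{Ma2} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\mathbb{F}_q[t]$}, arXiv:2611.23721.
\bibitem[McD]{McD} D. McDuff, \emph{Configuration spaces of positive and negative particles}, Topology 14 (1975).
\bibitem[Pal]{Pal} M. Palmer, \emph{Homological stability for oriented configuration spaces}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[Par]{Par} B. Pareigis, \emph{On braiding and dyslexia}, J. Algebra 171 (1995).
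\bibitem[RW]{RW} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, Ast\'erisque 422 (2020).
\bibitem[RWW]{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017).
\bibitem[Seg]{Seg} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).
\bibitem[Ven]{Ven} S. Venkatesh, \emph{Hilbert basis theorem and finite generation of invariants in symmetric fusion categories in positive characteristic}, arXiv:1507.05142.
\end{thebibliography}

\end{document}
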